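\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{\textbf{Q.E.D.}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\title[Rank inequality for elliptic curves]{Rank inequality for elliptic curves\\ over the function field of the plane}
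\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The aim of this paper is to bound the Mordell--Weil rank of an elliptic curve over $\C(x,y)$ by means of the genus of its discriminant curve. When this curve has only nodes and cusps, the bound is an absolute constant.

Let $K=\C(x,y)$ be the function field of $X=\PP^2$, and let $E$ be a non-constant elliptic curve over $K$. It has a minimal equation
$$
v^2=u^3+au+b,
$$
where $a$ and $b$ are forms of degrees $4h$ and $6h$ on $X$. The integer $h\ge1$ is the \emph{height} of $E$. We write $D$ for the reduced curve $4a^3+27b^2=0$, and $n\le 12h$ for its degree. A component $\Gamma$ of $D$ is an algebraic point on the generic line of a general pencil. As in [Ta], it has a geometric logarithmic discriminant $d(\Gamma)$. We put
$$
d(\Gamma)=\frac{2g(\wt\Gamma)-2}{\deg\Gamma},\qquad
\delta=3+\min_{\Gamma\subset D}d(\Gamma),
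$$
where $\wt\Gamma$ denotes the normalization. Then $1\le\delta\le n$. We use the same notation for any reduced plane curve $D$.

On a non-isotrivial curve of genus at least $2$ over a function field, the rational points are controlled by height inequalities, such as that of Tan [Ta]. In genus $1$ the heights of points are in general unbounded, and the basic problem is to bound the rank $r$ of $E(K)$. For the curves $v^2=u^3+b$, where $b=0$ is irreducible with only nodes and ordinary cusps, this is an old problem in the topology of plane curves. Indeed, $r$ is then the degree of the Alexander polynomial of $b=0$, that is, twice the irregularity of one of Zariski's cyclic multiple planes ([Za], [Li], [CL]). The following bounds are known.

\medskip
\begin{center}
\begin{tabular}{lll}
Shioda--Tate, & $r\le 10h-2$, & for every $E$,\\[2pt]
Cogolludo--Libgober, & $r\le \frac53n-2$, & for the curves just described,\\[2pt]
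Kloosterman, & $r\le (5.35+o(1))\,h$, & for the curves just described.
\end{tabular}
\end{center}
\medskip

\noindent
The first one follows by restriction to a general line (cf.\ [Sh]; see [GM] for related bounds). The other two are in [CL] and [Kl]. All of them grow linearly with $h$. On the other hand, the largest degree of such an Alexander polynomial found in [CL] is $8$, and it has been an open problem whether the degree is bounded. We prove the following inequality, which settles this problem.

\begin{thmA}
Let $E$ be a non-constant elliptic curve over $\C(x,y)$. Then
$$
\rk E(K)<1.2\cdot10^6\ \frac n\delta .
$$
More generally, let $A$ be an abelian variety over $K$ whose monodromy representation on $H_1(A,\C)$ is irreducible, and let $D$ be its curve of bad reduction. Then $\rk A(K)\le C\,n/\delta$, where $C$ depends only on $\dim A$.
\end{thmA}

For irreducible $D$, the ratio $n/\delta$ is roughly the arithmetic genus divided by the geometric genus. It stays bounded as soon as $D$ has many cusps, and cusps are often forced. This leads to the next statement.

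\begin{thmB}
Let $E$ be a non-constant elliptic curve over $\C(x,y)$, of arbitrary height. Suppose that either

{\rm(i)} $D$ has only nodes and ordinary cusps, or

{\rm(ii)} $a$ and $b$ are non-zero, and the curves $a=0$ and $b=0$ meet transversally.

\noindent Then $\rk E(K)<10^7$.
\end{thmB}

In (ii) the singularities of $D$ away from $a=b=0$ are arbitrary. For cyclic multiple planes the same method gives the following.

\begin{thmC}
Let $D=\{F=0\}$ be a reduced plane curve of degree $n$, let $N\ge2$ divide $n$, and let $Y$ be a desingularization of the surface $z^N=F$. Then
$$
q(Y)<7N^3\ \frac n\delta .
$$
If $D$ is irreducible and has only nodes and ordinary cusps, then its Alexander polynomial has degree less than $10^4$.
\end{thmC}

The order $n/\delta$ in Theorem C cannot be improved. If $D$ consists of $M$ general members of a general pencil and $N$ divides $M$, then $n/\delta=M$ and $q(Y)\ge(N-1)(M-2)/2$. We have not tried to optimize the numerical constants.

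We do not bound the rank of every elliptic curve over $\C(x,y)$. That would include the boundedness of ranks over $\C(x)$, which remains open; the present record there is $76$ [LZ]. For a curve defined over $\C(x)$, the curve $D$ is a union of lines and $\delta=1$, so Theorem A says nothing new.

Following Manin [Ma], we differentiate the logarithms of the rational points. Here we do it in two variables and to all orders. The logarithms are sections of a negative vector bundle, and modulo periods they are holomorphic along $D$. A Pl\"ucker-type formula then shows that their jets of order $k$ span a space of dimension $O(k)$, although all jets form a space of dimension about $k^2/2$. So the logarithms satisfy differential equations of bounded order. In the second step we show that a component of $D$ contributes a pole in high order only if it is a characteristic curve of these equations. A characteristic curve of large genus forces the equations to have large degree, and the Pl\"ucker formula allows this only for few orders. The filtration by osculating spaces and its fundamental forms are classical (cf.\ [GH]). The genus estimate is modelled on those for leaves of foliations (cf.\ [EK]).

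\section{Preliminaries}

Let $D\subset X=\PP^2$ be a reduced curve of degree $n\ge1$, and let $U=X-D$. We write $\Omega=\Omega^1_X$. The degree of a coherent sheaf is the degree of its first Chern class, so finite subsets of $X$ may always be neglected. A \emph{general point} of $D$ is a point outside a suitable finite set. Near such a point we use local coordinates $(f,w)$ in which $D$ is given by $f=0$.

\begin{definition}
A \emph{system of logarithms} along $D$ consists of a vector bundle $\cE$ on $X$ and complex local systems $0\ne\Lambda\subset W$ on $U$, such that $W$ is a subsheaf of the sheaf of holomorphic sections of $\cE$ and $V=W/\Lambda$ is constant. Near a general point of $D$ we require the following.

(i) Every element of $V$ is the class of a section of $W$ which extends holomorphically across $D$ as a section of $\cE$.

(ii) Every multivalued section of $\Lambda$ is a finite sum of terms $f^\alpha(\log f)^i\varphi$, where $\alpha\in\Q$, $\alpha>-1$, $i\ge0$, and $\varphi$ is a holomorphic section of $\cE$.
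\end{definition}

By (ii), the derivatives of order less than $k$ of a section of $\Lambda$ are $O(|f|^{-k})$ on sectors. Moreover the local monodromies of $\Lambda$ are quasi-unipotent. Since the meridians generate $H_1(U,\Z)$, the local system $\det\Lambda$ has finite order.

We shall need two examples. Let $A$ be an abelian variety over $K$ with trivial $K/\C$-trace, whose curve of bad reduction is $D$. Outside a finite set, $A$ extends to a smooth group scheme $\cA$ which is abelian over $U$ and is the N\'eron model at the generic points of $D$. Its Lie algebra extends to a vector bundle $\Lie\cA$ on $X$. Let $\Lambda_\Z$ be the local system of periods, and let $W_\Z$ be the sheaf of local sections $z$ of $\Lie\cA$ such that $\exp z\in A(K)$. The group $A(K)$ is finitely generated by the Lang--N\'eron theorem, and on $U$ we have an exact sequence of local systems
$$
0\longrightarrow\Lambda_\Z\longrightarrow W_\Z\longrightarrow A(K)\longrightarrow0 .
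$$

\begin{lemma}\label{abelian}
The connecting map $A(K)\to H^1(U,\Lambda_\Z)$ is injective. Let $\Lie\cA\to\cE$ be a generically surjective map to a non-zero vector bundle. Then the complex spans $\Lambda\subset W$ of the images of $\Lambda_\Z\subset W_\Z$ form a system of logarithms.
\end{lemma}

\begin{proof}
If $P$ has class zero, it has a single-valued logarithm $z$. Then $\exp(z/m)$ is a section of the finite \'etale cover $[m]^{-1}P$, so it is algebraic. Thus $P$ is divisible by every $m$, and $P=0$.

The periods span the fibers of $\Lie\cA$, so $\Lambda\ne0$. The local system $V$ is a quotient of $A(K)\otimes\C$, so it is constant. Near a general point of $D$, a multiple of any $P\in A(K)$ is a section of the identity component $\cA^0$. Since $\exp:\Lie\cA\to\cA^0$ is a surjective local isomorphism, this multiple has a holomorphic logarithm. This proves (i).

After a base change $f=s^e$, the N\'eron model $\cA'$ is semi-abelian. The periods then have the form $\varphi_0+\varphi_1\log s$, with $\varphi_0,\varphi_1$ holomorphic sections of $\Lie\cA'$ (cf.\ [FC]). By [Ed], $\Lie\cA$ is the module of $\mu_e$-invariants in $\Lie\cA'$. Hence its pullback contains $s^{e-1}\Lie\cA'$, and (ii) follows.
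\end{proof}

Next let $Y$ be as in Theorem C, chosen so that the automorphism $z\mapsto\zeta z$, $\zeta=e^{2\pi i/N}$, acts on it. Let $V_j$ be the $\zeta^j$-eigenspace of $H^0(Y,\Omega_Y^1)$. Then $V_0=0$.

\begin{lemma}\label{cyclic}
For $0<j<N$ there is a system of logarithms along $D$ with $\cE=\cO(-jn/N)$, $\rk\Lambda=1$ and $V=V_j$.
\end{lemma}

\begin{proof}
We regard $z$ as a multivalued section of $\cO(n/N)$. Let $W$ consist of the germs $z^{-j}\int\alpha$, where $\alpha\in V_j$ and $\int\alpha$ is any local primitive. This does not depend on the choice of a sheet of $Y$. The constants of integration give $\Lambda=\C\, z^{-j}$, which satisfies (ii), and $W/\Lambda=V_j$. Over a smooth point of $D$, the surface $Y$ has coordinates $(s,w)$ with $s^N=f$. The primitive of $\alpha$ vanishing at the origin is a $\zeta^j$-eigenfunction. So it is $s^j$ times a holomorphic function of $(f,w)$, and (i) holds.
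\end{proof}

The next lemma is a two-variable form of the criterion of Fuchs. Let $\cO_\Gamma\subset K$ be the local ring of $X$ at the generic point of an irreducible curve $\Gamma$. Choose \'etale coordinates $f,w\in\cO_\Gamma$ with $f$ a uniformizer.

\begin{lemma}\label{fuchs}
Let $M$ be a $K$-vector space of dimension $\ell$ with a flat connection which has a regular singularity along $\Gamma$. For $e\in M$ and $i,j\ge0$, we have
$$
f^i\partial_f^i\partial_w^j\,e\ \in\sum_{i'+j'<\ell}\cO_\Gamma\cdot f^{i'}\partial_f^{i'}\partial_w^{j'}e .
$$
\end{lemma}

\begin{proof}
Let $T_m$ be the $\cO_\Gamma$-module generated by the $f^i\partial_f^i\partial_w^je$ with $i+j<m$, and let $T=\bigcup T_m$. The operators $f\partial_f$ and $\partial_w$ map $T_m$ to $T_{m+1}$ and preserve $fT$. By regularity $T$ lies in a lattice, so it is free of rank at most $\ell$. If $m\ge1$ and $T_m+fT=T_{m+1}+fT$, then this module contains $e$ and is stable under both operators, so it is $T$. Therefore the images of the $T_m$ increase strictly until they fill $T/fT$. Hence $T_\ell+fT=T$, and $T_\ell=T$ by Nakayama's lemma.
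\end{proof}

Let $\sigma$ be a non-zero section of $(\Sym^c\Omega)(e)$, with $c\ge1$. An irreducible curve $\Gamma$ is \emph{integral} for $\sigma$ if $\sigma$ vanishes on the tangent vectors of $\Gamma$.

\begin{lemma}\label{web}
We have $e\ge 2c$. The components of $D$ which are integral for $\sigma$ have total degree at most $2ce\,n/\delta$.
\end{lemma}

\begin{proof}
Let $\Pi\subset\PP^2\times\check\PP^2$ be the variety of incident points and lines. Then $\sigma$ is a section of $\cO_\Pi(e-2c,c)$. The prime components $Z_i$ of its divisor, repeated according to their multiplicities, have bidegrees $(a_i,c_i)$ with $a_i,c_i\ge0$. Putting $e_i=a_i+2c_i$, we get $\sum c_i=c$ and $\sum e_i=e$. In particular $e\ge2c$. A curve $\Gamma$ is integral if and only if its tangential lift $\widehat\Gamma\subset\Pi$ lies in some $Z_i$.

If $c_i=0$, then $Z_i$ is the inverse image of a plane curve of degree $e_i$. If $c_i>0$, then $Z_i\to X$ is \'etale outside a finite set and a discriminant curve of degree at most $2(c_i-1)e_i$. Let $R$ be the union of all these plane curves. Then $\deg R\le2ce$. We claim that every integral curve $\Gamma\not\subset R$ satisfies
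\begin{equation}\label{genus}
d(\Gamma)+3\le ce .
\end{equation}

Let $\widehat\Gamma\subset Z_i$. In a chart of $\Pi$ with contact form $dy-p\,dx$, let $G(x,y,p)=0$ be the equation of $Z_i$. Consider the characteristic vector field
$$
G_p\,(\partial_x+p\,\partial_y)-(G_x+p\,G_y)\,\partial_p .
$$
The contact distribution has determinant $\cO_\Pi(1,1)$, so these fields define a vector field on $Z_i$ twisted by $\cO_\Pi(a_i-1,c_i-1)$. It is tangent to $\widehat\Gamma$. It does not vanish identically on $\widehat\Gamma$, because $\Gamma\not\subset R$. In characteristic zero, a derivation of the coordinate ring of a curve extends to the normalization [Se]. We obtain a non-zero section of $T_{\wt\Gamma}\otimes\cO_\Pi(a_i-1,c_i-1)$, and so
$$
2g(\wt\Gamma)-2\le(a_i-1)\deg\Gamma+(c_i-1)\deg\Gamma^* .
$$
Here $\deg\Gamma^*$ is the class of $\Gamma$, which is $0$ for a line.

Fix a general point $o\in X$. The points $x$ such that $(x,\overline{ox})\in Z_i$ lie on a curve of degree $a_i+c_i$ which does not contain $\Gamma$. This curve passes through the points of contact of the tangents from $o$ to $\Gamma$. Thus $\deg\Gamma^*\le(a_i+c_i)\deg\Gamma$, and
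$$
d(\Gamma)+3\le a_i+2+(c_i-1)(a_i+c_i)\le c_ie_i .
$$
This proves \eqref{genus}.

If $ce<\delta$, then all integral components of $D$ lie in $R$, and $\deg R\le2ce\le 2ce\,n/\delta$. If $ce\ge\delta$, then $\deg D=n\le ce\,n/\delta$.
\end{proof}

\section{The inequality for systems of logarithms}

In this section $(\cE,\Lambda,W)$ is a system of logarithms along $D$. We put
$$
\rho=\rk\cE,\qquad\ell=\rk\Lambda,\qquad r=\dim V .
$$

\begin{theorem}\label{main}
Let $t\ge1$ be a real number such that every non-zero subsheaf of $\cE$ has slope at most $-n/t$. Put $c_*=\rho\lfloor2\ell t-1\rfloor$. Then
$$
r+\ell\ \le\ t\left(2\ell^3c_*+\ell^5c_*(c_*+1)\,\frac n\delta\right)\ \le\ 5\rho^2\ell^7t^3\,\frac n\delta .
$$
\end{theorem}

We begin with some notation. Put $\nu=n/t$. The bundle $J^k\cE$ of $k$-jets has graded pieces $\Sym^i\Omega\otimes\cE$, and $\Omega\subset\cO(-1)^{\oplus3}$. Hence every non-zero subsheaf of $\Sym^k\Omega\otimes\cE$ or of $J^k\cE$ has slope at most $-\nu$.

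By [De], $W\otimes\cO_U$ is in a unique way an algebraic vector bundle with a flat connection $\nabla$ having regular singularities. We denote its generic fiber by $W_K$, and define $\Lambda_K\subset W_K$ in the same way. Then $W_K/\Lambda_K=V\otimes K$. For a local section $\psi=\sum\psi_iz_i$, with functions $\psi_i$ and sections $z_i$ of $W$, put
$$
j^k\psi=\sum\psi_i\,j^k(z_i)\in J^k\cE .
$$
The maps $j^k$ are $\cO$-linear. They have moderate growth along $D$ by Definition 1.1, so they are algebraic. Let $N_0=W_K$, and let $N_k\subset W_K$ be the kernel of $j^{k-1}$. On $N_k$, the map $j^k$ takes values in $\Sym^k\Omega\otimes\cE\otimes K$, and its kernel is $N_{k+1}$. Let $\cS_k\subset\Sym^k\Omega\otimes\cE$ be the saturated subsheaf with generic fiber $j^k(N_k)$. We put
$$
c_k=\rk\cS_k,\qquad m_k=c_0+\dots+c_{k-1},\qquad x_k=-\deg\cS_k-c_k\nu\ \ge0 .
$$

We view sections of $\cS_k$ as symmetric $k$-linear forms with values in $\cE$, and write $\iota_\xi$ for the contraction with a vector field $\xi$. Differentiating the equations $j^{k-1}\psi=0$, we find for $\psi\in N_k$ and $k\ge1$ that
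\begin{equation}\label{contract}
\nabla_\xi\psi\in N_{k-1},\qquad j^{k-1}(\nabla_\xi\psi)=-\iota_\xi\,j^k\psi .
\end{equation}
In particular, $\iota_\xi$ maps $\cS_k$ to $\cS_{k-1}$.

Let $M$ be $\Lambda_K$ or $W_K$. If $M\cap N_k=M\cap N_{k+1}$, then this subspace is $\nabla$-stable by \eqref{contract}. So it is locally spanned by sections of $W$. These lie in $N_1$, hence they vanish as sections of $\cE$, and the subspace is zero. It follows that
\begin{equation}\label{finite}
\Lambda_K\cap N_k=0\quad(k\ge\ell),\qquad N_k=0\quad(k\ge r+\ell),\qquad\sum_kc_k=r+\ell .
\end{equation}

For $k\ge\ell$, let $\cW_k$ be the sheaf of those $\psi\in W_K$ which are regular on $U$, and for which both $j^{k-1}\psi$ and the image of $\psi$ in $V\otimes K$ are regular along $D$. By \eqref{finite} it embeds in $J^{k-1}\cE\oplus(V\otimes\cO)$, so it is coherent. Put
$$
\cL_k=\cW_k\cap\Lambda_K,\qquad\cN_k=\cW_k\cap N_k .
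$$
By Definition 1.1(i), the sequence
\begin{equation}\label{exact}
0\longrightarrow\cL_k\longrightarrow\cW_k\longrightarrow V\otimes\cO\longrightarrow0
\end{equation}
is exact outside a finite set. Note also that $\cN_{k+1}=\cN_k\cap N_{k+1}$.

\begin{lemma}\label{growth}
For $k\ge\ell$ we have
$$
m_k\nu-k\ell n\le\deg\cN_k\le0 .
$$
In particular $m_k\le k\ell t$.
\end{lemma}

\begin{proof}
By \eqref{finite}, $\cN_k$ embeds in the trivial bundle $V\otimes\cO$, so $\deg\cN_k\le0$.

Near a general point of $D$, the map $j^{k-1}$ identifies $\cL_k$ with a subbundle of $J^{k-1}\cE$. Let $z_1,\dots,z_\ell$ be a basis of $\Lambda$. Then $z_1\wedge\dots\wedge z_\ell$ is a multivalued section of $\det\cL_k$ without zeros on $U$. It is $O(|f|^{-k\ell})$ along $D$, and a power of it is single-valued. Hence $\deg\cL_k\ge-k\ell n$, and $\deg\cW_k\ge-k\ell n$ by \eqref{exact}. Finally, $\cW_k/\cN_k$ is a subsheaf of $J^{k-1}\cE$ of rank $m_k$, so its degree is at most $-m_k\nu$.
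\end{proof}

\begin{lemma}\label{injective}
There is an integer $k_0$ with $1\le k_0\le2\ell t-1$ and a rational vector field $\xi$ such that $\iota_\xi:\cS_k\otimes K\to\cS_{k-1}\otimes K$ is injective for all $k\ge k_0$. Consequently
$$
c_*\ge c_{k_0-1}\ge c_{k_0}\ge c_{k_0+1}\ge\cdots .
$$
\end{lemma}

\begin{proof}
Let $\alpha$ be a non-zero rational $1$-form with $\alpha(\xi)=0$. The kernel of $\iota_\xi$ on $\Sym^k\Omega\otimes\cE\otimes K$ consists of the elements $\alpha^k\otimes e$. If $\alpha^{k+1}\otimes e$ lies in $\cS_{k+1}\otimes K$, then $\alpha^k\otimes e$ lies in $\cS_k\otimes K$ by contraction. So if $\iota_\xi$ is injective in one degree, it is injective in all higher degrees.

Let $k_0\ge1$ be the least degree in which some $\iota_\xi$ is injective. For $1\le k<k_0$ and every $\alpha\ne0$, the space $\cS_k\otimes K$ contains a non-zero element $\alpha^k\otimes e_\alpha$. These elements are linearly independent for $k+1$ pairwise non-proportional forms $\alpha$. Thus $c_k\ge k+1$ for $0\le k<k_0$, the case $k=0$ being clear.

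If $k_0\ge\ell$, Lemma \ref{growth} gives $k_0(k_0+1)/2\le k_0\ell t$, that is, $k_0\le2\ell t-1$. If $k_0<\ell$, the same bound holds because $t\ge1$. Finally $c_{k_0-1}\le\rho k_0\le c_*$.
\end{proof}

For $k\ge\ell$, the rational map $j^k$ from $\cN_k$ to $\cS_k$ is regular on $U$. Let $D_k$ be the union of the components of $D$ along which it has a pole, and put $n_k=\deg D_k\le n$.

\begin{lemma}\label{poles}
Let $k\ge\ell$. Then
$$
\deg\cN_k-\deg\cN_{k+1}\le\deg\cS_k+\ell^2n_k .
$$
If $\Gamma$ is a component of $D_k$, then for some $i$ with $k-\ell<i\le k$, the contraction $\cS_i\otimes\C(\Gamma)\to\cS_{i-1}\otimes\C(\Gamma)$ with the tangent direction of $\Gamma$ is not injective.
\end{lemma}

\begin{proof}
We work over $\cO_\Gamma$, with coordinates $(f,w)$ and a basis of $\cE$. Let $e_1,\dots,e_\rho\in\Lambda_K^\vee$ be the components of $j^0$ on $\Lambda_K$. The components of $j^k$ on $\Lambda_K$ are the covariant derivatives $\partial_f^i\partial_w^je_a$ with $i+j\le k$.

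Write a monomial of order $k$ in $\partial_f,\partial_w$ as $P_1P_2$, with $P_1$ of order $\ell$, and apply Lemma \ref{fuchs} to $e=P_2e_a$. We see that $f^\ell P_1P_2e_a$ is an $\cO_\Gamma$-linear combination of derivatives of order less than $k$. If $P_1=\partial_w^\ell$, the same is true without the factor $f^\ell$. Hence for $\lambda\in\cL_k$ the jet $f^\ell j^k\lambda$ is regular. So are the components of $j^k\lambda$ which involve $\partial_w$ at least $\ell$ times.

It follows that $f^\ell\cL_k\subset\cL_{k+1}$, so $\cL_k/\cL_{k+1}$ has length at most $\ell^2$. By \eqref{exact} we have $\cW_k=\cW_{k+1}+\cL_k$ and $\cW_k/\cW_{k+1}\cong\cL_k/\cL_{k+1}$. The module $(j^k\cN_k+\cS_k)/\cS_k$ is a subquotient of $\cW_k/\cW_{k+1}$, so its length is at most $\ell^2$. Since $j^k\cN_k\cong\cN_k/\cN_{k+1}$, we obtain the inequality by summing over the components of $D_k$.

Now let $\psi\in\cN_k$, and suppose that $j^k\psi$ has a pole of order $m>0$ along $\Gamma$. Since $\psi\in\cW_{k+1}+\cL_k$, the contraction $(\iota_{\partial_w})^\ell j^k\psi$ is regular. Thus $f^mj^k\psi$ gives a non-zero element of $\cS_k\otimes\C(\Gamma)$ which is killed by $(\iota_{\partial_w})^\ell$. One of these $\ell$ contractions is therefore not injective.
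\end{proof}

We call an index $k$ \emph{stationary} if $k\ge k_0+\ell-1$ and $c_{k-\ell}=c_k>0$.

\begin{lemma}\label{stationary}
If $k$ is stationary and $c_k=c$, then $x_{k-\ell}<\dots<x_k$ and
$$
n_k\le\frac{2cn}{\delta}\,(x_k-x_{k-\ell}).
$$
\end{lemma}

\begin{proof}
Let $k-\ell<i\le k$. Then $i\ge k_0$, and $\cS_i$ and $\cS_{i-1}$ both have rank $c$. The determinant of $\iota_\xi:\cS_i\to\cS_{i-1}$ is a form of degree $c$ in $\xi$. It defines a section
$$
\sigma_i\in H^0\bigl(X,\ \Sym^c\Omega\otimes\det\cS_{i-1}\otimes(\det\cS_i)^{-1}\bigr)
=H^0\bigl(X,(\Sym^c\Omega)(x_i-x_{i-1})\bigr),
$$
which is non-zero by Lemma \ref{injective}. By Lemma \ref{poles}, every component of $D_k$ is integral for one of these $\sigma_i$. We apply Lemma \ref{web} to each of them and add.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Add the inequalities of Lemma \ref{poles} for all $k\ge\ell$, and use Lemma \ref{growth} for $k=\ell$. By \eqref{finite} we get
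\begin{equation}\label{plucker}
(r+\ell)\,\nu\ \le\ \ell^2n+\sum_{k\ge\ell,\ c_k>0}(\ell^2n_k-x_k).
\end{equation}
We divide the indices of this sum into two classes.

\emph{Case} I. \emph{The index $k$ is not stationary.} There are at most $k_0-1$ such indices below $k_0+\ell-1$. For any other one, there is an $i\ge k_0$ with $k-\ell<i\le k$ and $c_{i-1}>c_i>0$. By Lemma \ref{injective} there are at most $c_*-1$ such $i$. Each term of the sum is at most $\ell^2n$. Together with the first term of \eqref{plucker}, these indices contribute at most
$$
\ell^2n\,\bigl(k_0+\ell(c_*-1)\bigr)\le2\ell^3c_*\,n .
$$

\emph{Case} II. \emph{The index $k$ is stationary.} Fix $c$ with $1\le c\le c_*$. The stationary indices with $c_k=c$ form an interval, on which $x_k$ increases. The terms with $x_k\ge\ell^2n$ are not positive. The remaining indices form an initial segment of the interval. Since all the $x_i$ are non-negative, the sum of $x_k-x_{k-\ell}$ over this segment is at most $\ell\cdot\ell^2n$. By Lemma \ref{stationary}, the contribution for this value of $c$ is at most $2c\,\ell^5n^2/\delta$. The total contribution is at most
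$$
\ell^5c_*(c_*+1)\,n^2/\delta .
$$

Dividing \eqref{plucker} by $\nu=n/t$, we obtain the first inequality. For the second one, put $B=2\rho\ell t$. Then $c_*\le B-1$, so $c_*(c_*+3)\le(B-1)(B+2)\le\frac98B^2$. It remains to use $\delta\le n$.
\end{proof}

\section{The proofs of Theorems A, B and C}

\begin{proof}[Proof of Theorem A]
In all cases the $K/\C$-trace is trivial and the monodromy is non-trivial, so $D\ne\emptyset$. We use the notation of Lemma \ref{abelian}.

\emph{Case} I. \emph{Elliptic curves.} We take $\cE=\Lie\cA=\cO(-h)$. Since $n\le12h$, we may take $t=12$.

If $j(E)$ is not constant, the monodromy group has finite index in $SL_2(\Z)$. Hence $\Lambda_\Z\otimes\C$ is irreducible and maps isomorphically onto $\Lambda$. By Lemma \ref{abelian}, the composite
$$
E(K)\otimes\C\longrightarrow V\longrightarrow H^1(U,\Lambda)
$$
is injective. So $\rk E(K)=\dim V$, and Theorem \ref{main} with $\rho=1$, $\ell=2$ gives
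$$
\rk E(K)\le5\cdot2^7\cdot12^3\,\frac n\delta<1.2\cdot10^6\,\frac n\delta .
$$

If $j(E)$ is constant, then $\Lambda$ has rank $1$, and as a real local system it is $\Lambda_\Z\otimes\R$. Now the composite $E(K)\otimes\R\to V\to H^1(U,\Lambda)$ is injective. Thus $\rk E(K)\le2\dim V\le10\cdot12^3\,n/\delta$.

\emph{Case} II. \emph{Abelian varieties.} Let $\omega$ be the dual of $\Lie\cA$. We first recall why
\begin{equation}\label{height}
\deg\omega\ge\eta\,n,
\end{equation}
with $\eta>0$ depending only on $\dim A$.

Let $L$ be a general line, and let $\pi:L'\to L$ be the Galois cover which trivializes $A[3]$. Its degree is bounded in terms of $\dim A$. Over $L'$ the N\'eron model $\cA'$ is semi-abelian. Its Hodge bundle $\omega'$ has non-negative degree and is a subsheaf of $\pi^*\omega$. The inclusion is strict over every point at which the fiber of $\cA^0$ is not semi-abelian.

By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarization. There is a weight $m$, depending only on $\dim A$, such that the Siegel cusp forms of weight $m$ have no common zero on the moduli space of principally polarized abelian varieties of dimension $8\dim A$ (cf.\ [FC], Ch.~V). Pulling back a suitable one, we see that $\cA'$ has at most $8m\deg\omega'$ bad fibers. So each of the $n$ points of $L\cap D$ contributes at least $1/(8m)$ to $\deg\pi^*\omega$. This proves \eqref{height}.

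Let $\cE$ be the dual of the maximal destabilizing subsheaf of $\omega$. It is semistable of slope at most $-\eta n/\dim A$, and $\Lie\cA\to\cE$ is generically surjective. By irreducibility $\Lambda=\Lambda_\Z\otimes\C$. As in Case I, we get $\rk A(K)=\dim V$. Now apply Theorem \ref{main} with $\rho\le\dim A$, $\ell=2\dim A$ and $t=\max(1,\eta^{-1}\dim A)$.
\end{proof}

Let $\kappa(\Gamma)$ be the number of ordinary cusps of an irreducible plane curve $\Gamma$. A general projection $\wt\Gamma\to\PP^1$ is ramified at each cusp. By the Hurwitz formula,
\begin{equation}\label{cusps}
d(\Gamma)+3>\frac{\kappa(\Gamma)}{\deg\Gamma}.
\end{equation}
The cusps we need are supplied by the following lemma, whose numerical criterion is a classical one (cf.\ [No]).

\begin{lemma}\label{many}
Let $D$ be irreducible with only nodes and ordinary cusps. Suppose that either

{\rm(a)} $D$ is the discriminant curve of an elliptic curve over $K$ with non-constant $j$-invariant, or

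{\rm(b)} $q(Y)>0$ for some surface $Y$ as in Theorem C.

\noindent Then $6\kappa(D)\ge n^2$, and hence $n/\delta<6$.
\end{lemma}

\begin{proof}
Let $X'\to X$ be obtained by three blow-ups over each cusp, so that the total transform of $D$ has normal crossings. The strict transform $D'$ satisfies $D'^2=n^2-6\kappa(D)$. By \eqref{cusps}, it is enough to prove that $D'^2\le0$.

In case (a), the $j$-invariant extends to a morphism $X'\to\PP^1$ by Borel's theorem [Bo]. It must have a pole along $D$. So $D'$ lies in a fiber, and $D'^2\le0$.

In case (b), we have $H^1(Y,\cO_Y)=\bigoplus_{i=1}^{N-1}H^1(X',L_i^{-1})$. Here $L_i$ is numerically equivalent to the fractional part of $i/N$ times the total transform of $D$ ([EV], \S3). Thus $L_i\equiv(i/N)D'+\Delta_i$, where $\Delta_i$ is supported on the exceptional curves and has coefficients in $[0,1)$. If $D'^2>0$, then $D'$ is nef and big. The Kawamata--Viehweg vanishing theorem then gives $q(Y)=0$, a contradiction.
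\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem A, it is enough to show that either $E(K)$ has rank $0$ or $n/\delta<6$.

Assume (ii), and let $\Gamma$ be a component of $D$. At a zero of $a$ on $\Gamma$, the form $b$ vanishes too, and $a,b$ are local coordinates. So $\Gamma$ has an ordinary cusp there, at which it meets $a=0$ with multiplicity $2$. By B\'ezout's theorem, $\kappa(\Gamma)=2h\deg\Gamma$. Now \eqref{cusps} gives $\delta>2h\ge n/6$.

Assume (i). Suppose first that $D$ is reducible, and write $D=D_1\cup D_2$ without common components. The two curves meet transversally. Let $U'$ be the complement in $U$ of a general line. By the theorem of Oka and Sakamoto [OS], $\pi_1(U')=G_1\times G_2$, where $G_i$ is generated by the meridians of $D_i$.

The local system $\Lambda$ of Case I above is irreducible. Hence $\Lambda=\Lambda_1\otimes\Lambda_2$, with $\Lambda_i$ an irreducible representation of $G_i$. Both factors are non-trivial, because $E$ has bad reduction along every component of $D$. The K\"unneth formula gives $H^1(U',\Lambda)=0$. Since $E(K)\otimes\R$ embeds in $H^1(U,\Lambda)\subset H^1(U',\Lambda)$, the rank is $0$.

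Now let $D$ be irreducible. If $j(E)$ is not constant, we apply Lemma \ref{many}(a). If $j(E)$ is constant, then $E$ is the twist of a constant curve $E_0$ by a character of $H_1(U,\Z)=\Z/n\Z$, of some order $N\ge2$. A point of infinite order gives a non-constant map $Y\to E_0$. So $q(Y)>0$, and we apply Lemma \ref{many}(b).
\end{proof}

\begin{proof}[Proof of Theorem C]
We apply Theorem \ref{main} to the systems of Lemma \ref{cyclic}, with $\rho=\ell=1$ and $t=N/j$. This gives
$$
q(Y)=\sum_{j=1}^{N-1}\dim V_j\le5N^3\,\frac n\delta\,\sum_{j\ge1}j^{-3}<7N^3\,\frac n\delta .
$$

Let $D$ be irreducible with only nodes and ordinary cusps. By [Za] and [Li], its Alexander polynomial is $1$ unless $6$ divides $n$. In the latter case it is $(T^2-T+1)^q$, where $q=\dim V_1+\dim V_5$ is the irregularity of the surface $Y$ for $N=6$.

If $q>0$, then $n/\delta<6$ by Lemma \ref{many}. For $V_1$ we have $t=6$ and $c_*=11$. For $V_5$ we have $t=6/5$ and $c_*=1$. The first inequality of Theorem \ref{main} yields
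$$
q<6\,(22+132\cdot6)+\tfrac65\,(2+2\cdot6)<5000 .
$$
Thus the degree $2q$ is less than $10^4$.
\end{proof}

\end{document}
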